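\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\UU}{\mathcal U}
\newcommand{\Pol}{\mathcal P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{Conv}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\step}[1]{\par\vspace*{2mm}\noindent\textsc{#1}}

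\begin{document}

\title[Convex discrepancy and affine surface area]{Convex discrepancy of random points in three dimensions and affine surface area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $n$ independent uniform points in a convex body $K\subset\R^3$ of volume $1$. Let $D_n^*(K)$ be the largest deviation of the number of points in a convex set from its mean. Dimension three is critical for this problem, and the bounds of Stute [\textit{Ann.\ Probab.} 5 (1977)] and Dudley [\textit{Z.\ Wahrsch.\ Verw.\ Gebiete} 61 (1982)] differ by a power of $\log n$. We show that almost surely
$$
D_n^*(K)\sim c_*\,\Omega^*(K)\,\sqrt n\,(\log n)^{3/4},
$$
where $\Omega^*(K)$ is the maximal affine surface area of a convex subset of $K$. The absolute constant $c_*$ is expressed through the maximum of the isonormal Gaussian process penalized by a Sobolev seminorm. Sets of nearly maximal discrepancy approach the maximizers of the affine surface area, and the limit is largest exactly for ellipsoids. We also find the asymptotics of the expected first intrinsic volume of the $0/1$-polytope formed by the traces of convex sets on the sample.
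\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Convex discrepancy}
Let $K\subset\R^d$ be a convex body of volume $1$, and let $X_1,X_2,\ldots$ be independent and uniformly distributed in $K$. The \textit{convex discrepancy} of the first $n$ points is
$$
D_n^*(K)=\sup_{T\subset K}|D_n(T)|,\qquad D_n(T)=\#\{i\le n\colon X_i\in T\}-n\Vol(T).
$$
Here and below, $T$ denotes a non-empty compact convex set. The ratio $D_n^*(K)/n$ is also called the isotropic discrepancy.

In the plane, $D_n^*$ is of order $\sqrt n$, and Bolthausen~\cite{bolthausen} proved a functional central limit theorem. For $d\ge4$ the order is $n^{(d-1)/(d+1)}$; see Schmidt~\cite{schmidt} for the lower bound and Kur, Dagan and Rakhlin~\cite{kdr} for the upper bound. The two regimes meet at $d=3$. For the three-dimensional cube, Stute~\cite{stute} obtained the upper bound $\sqrt n(\log n)^{3/2}$. Chaining with Bronshtein's entropy estimate~\cite{bronshtein} improves this to $\sqrt n\log n$; see~\cite{kdr}. Dudley~\cite{dudley} proved the lower bound $\sqrt{n\log n}\,(\log\log n)^{-1/2-\delta}$ for every $\delta>0$. We know of no sharper published bounds.

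We determine the exact asymptotics in this remaining case. From now on, $d=3$.

\subsection{Affine surface area}\label{subsec:asa}
If $T\subset\R^3$ has interior points, its \textit{affine surface area} is
$$
\Omega(T)=\int_{\partial T}\kappa^{1/4}\,\dd\mathcal H^2,
$$
where $\kappa$ is the Gauss curvature, which exists almost everywhere. Otherwise, $\Omega(T)=0$. We need the following facts; see~\cite{lutwak}, \cite{hug} and~\cite[Section~10.5]{schneider}. The functional $\Omega$ is upper semicontinuous in the Hausdorff metric $d_H$ and homogeneous of degree $3/2$. It satisfies
\begin{equation}\label{eq:affine_iso}
\Omega(T)^2\le12\pi\Vol(T),
\end{equation}
and the only bodies of positive volume giving equality are the ellipsoids. Further,
\begin{equation}\label{eq:asa_dual}
\Omega(T)=\int_{\mathbb S^2}F_T^{3/4}\,\dd\mathcal H^2,
\end{equation}
where $F_T(e)$ is the determinant, on $e^\perp$, of the almost everywhere defined Hessian of the support function at $e$. Finally, a piece of $\partial T$ which is the graph of a convex function $f$ over $A\subset\R^2$ contributes $\int_A(\det D^2f)^{1/4}$ to $\Omega(T)$. We put
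$$
\Omega^*(K)=\max_{T\subset K}\Omega(T).
$$

\subsection{The isonormal process with a Sobolev penalty}
Let $\xi$ be the isonormal process over $L^2(\R^2\times\R)$, that is, the centered Gaussian process whose covariance is the scalar product. For $u\in C_c^\infty(\R^2)$ define
$$
W(u)=\xi\bigl(\ind_{\{y<u(x)\}}-\ind_{\{y<0\}}\bigr),\qquad
\EE(u)=\int(\Delta u)^2,\qquad J(u)=W(u)-\EE(u).
$$
Thus $W(0)=0$ and $\E(W(u)-W(u'))^2=\|u-u'\|_1$. For $N\ge1$ let
\begin{equation}\label{eq:Lambda}
\Lambda(N)=\sup\Bigl\{\E\max_{u\in\UU}J(u)\colon \UU\subset C_c^\infty((0,1)^2),\ 1\le\#\UU\le N\Bigr\}.
\end{equation}

\begin{proposition}\label{prop:lambda}
The limit $\lambda=\lim_{N\to\infty}\Lambda(N)/\log\log N$ exists, and $0<\lambda<\infty$.
\end{proposition}

The constant appearing in all our results is
$$
c_*=\frac43\,\lambda^{3/4}.
$$
We do not know its numerical value.

\subsection{Main results on the discrepancy}

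\begin{theorem}\label{theo:main}
For every convex body $K\subset\R^3$ of volume $1$,
$$
\lim_{n\to\infty}\frac{D_n^*(K)}{\sqrt n\,(\log n)^{3/4}}=c_*\,\Omega^*(K)
$$
almost surely and in $L^1$. Moreover, the following holds with probability one. If $T_n\subset K$ satisfy $|D_n(T_n)|/D_n^*(K)\to1$, then every accumulation point $T$ of $(T_n)$ satisfies $\Omega(T)=\Omega^*(K)$.
\end{theorem}

\begin{example}
By~\eqref{eq:affine_iso}, the limit is at most $c_*\sqrt{12\pi}$, with equality if and only if $K$ is an ellipsoid. In that case the sets of nearly maximal discrepancy converge to $K$ itself.
\end{example}

We deduce Theorem~\ref{theo:main} from a local statement which also allows weights. Let $\zeta$ be a random variable with $\E\zeta^2=1$ and $\E e^{2|\zeta|}<\infty$; the constants $\pm1$ are admitted. Attach independent copies $\zeta_i$ of $\zeta$ to the points $Y_i$ of a Poisson process of intensity $n$ in $\R^3$, and put
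$$
\nu_n(\phi)=\frac1{\sqrt n}\Bigl(\sum_i\zeta_i\phi(Y_i)-n\,\E\zeta\int\phi\Bigr),\qquad \nu_n(T)=\nu_n(\ind_T).
$$

\begin{theorem}\label{theo:local}
For every non-empty compact convex set $T_0\subset\R^3$,
$$
\lim_{\delta\downarrow0}\,\limsup_{n\to\infty}\frac1{(\log n)^{3/4}}\,\E\sup_{d_H(T,T_0)<\delta}\nu_n(T)=c_*\,\Omega(T_0).
$$
The same holds with $\liminf$ in place of $\limsup$.
\end{theorem}

\begin{remark}[On measurability]\label{rem:measurable}
If $T_k\supset T$ and $T_k\to T$, then $\nu_n(T_k)\to\nu_n(T)$. Hence a supremum over an open family of convex sets equals the supremum over a countable subfamily of bodies with $C^\infty$ boundary. Likewise, whenever we take the expectation of a supremum over functions, the family is understood to be countable.
\end{remark}

\subsection{Application to intrinsic volumes}
The subsets of the sample cut out by convex sets span the random polytope
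$$
P_n=\conv\{(\ind_T(X_1),\ldots,\ind_T(X_n))\colon T\subset K\}\subset\R^n.
$$
By Sudakov's formula~\cite{sudakov}, the first intrinsic volume $V_1(P)$ of a polytope $P\subset\R^n$ equals $\sqrt{2\pi}\,\E\max_{p\in P}\langle p,G\rangle$, where $G$ is a standard Gaussian vector. Gaussian weights $\zeta$ therefore give the next result.

\begin{theorem}\label{theo:V1}
As $n\to\infty$, we have $\E V_1(P_n)\sim\sqrt{2\pi}\,c_*\,\Omega^*(K)\sqrt n\,(\log n)^{3/4}$.
\end{theorem}

Theorems~\ref{theo:main}, \ref{theo:local} and~\ref{theo:V1} are proved in Section~\ref{sec:global}.

\subsection{The method and related work}
The exponent $3/4$ is known from planar matching problems, where it governs the discrepancy of regions bounded by monotone or rectifiable curves; see Shor~\cite{shor}, Leighton and Shor~\cite{leighton_shor}, Rhee and Talagrand~\cite{rhee_talagrand} and Talagrand~\cite{talagrand}. Building a competitor scale by scale goes back to Ajtai, Koml\'os and Tusn\'ady~\cite{akt} and to~\cite{shor}. Otto, Palmieri and Wagner~\cite{opw} studied a counterpart of~\eqref{eq:Lambda} for curves penalized by the Dirichlet energy, and showed that the leading term of the optimal value is deterministic. Proposition~\ref{prop:lambda} is an analogue for surfaces. In the plane, maximizers of the affine perimeter arise as limit shapes of convex polygons in the work of B\'ar\'any~\cite{barany}.

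Our proofs use the martingale formed by the dyadic averages of the Hessian of a convex function. It takes values in the cone of positive semidefinite matrices, on which $(\det H)^{1/4}$ is concave. We use this function as a Bellman function in the manner of Burkholder~\cite{burkholder}. Up to an affine change of variables, its second variation at every positive definite matrix is a multiple of $\EE$. This is why the single constant $\lambda$ suffices.

\section{The penalized Gaussian problem: Existence of the constant}\label{sec:cell}

\subsection{Notation}
The letter $C$ denotes constants which may change from line to line, and $|A|$ is the area of $A\subset\R^2$. Matrices carry the Hilbert--Schmidt norm. Let $Q_0=[0,1)^2$, and let $\DD_j$ be the set of its half-open dyadic subsquares of side $2^{-j}$. We call $j$ the \textit{level} of these squares. Averages over a square $Q$ are written $\langle\cdot\rangle_Q$. Functions in $C_c^\infty(A)$ are supported in the interior of $A$. For a function $u$ on $Q_0$ and a square $Q$ with lower left corner $x_Q$, put
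$$
u^Q(x)=|Q|\,u\bigl(|Q|^{-1/2}(x-x_Q)\bigr),\qquad x\in Q,
$$
and $u^Q=0$ elsewhere. For $A\subset\R^2$ and bounded functions $g,h$, we denote by $W_A(g,h)$ and $\nu_A(g,h)$ the values of $\xi$ and $\nu_n$ at
$$
\ind_A(x)\bigl(\ind_{\{y<h(x)\}}-\ind_{\{y<g(x)\}}\bigr).
$$
These quantities are additive in $A$, and $\nu_A(f,g)+\nu_A(g,h)=\nu_A(f,h)$. The laws of $\xi$ and $\nu_n$ are invariant under the maps $(x,y)\mapsto(x,y+g(x))$.

For real $s$ and an invertible matrix $S$, the process $u\mapsto W(s\,u\circ S)$ has the law of $|s|^{1/2}|\det S|^{-1/2}W$. In particular, $u\mapsto J(u^Q)$ has the law of $|Q|J$.

Let $\UU=-\UU$ be finite, let $e$ be an even and $l$ an odd function on $\UU$, and let $\sigma^2\ge\max_{\UU}\|u\|_1$. Put $\Gamma=\max_\UU(W-e+l)$. The mean of $\Gamma$ is an even convex function of $l$, so it is at least $\E\max_\UU(W-e)$. Gaussian concentration now gives
\begin{equation}\label{eq:lower_tail}
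\E e^{s(\mu-\Gamma)}\le e^{s^2\sigma^2/2}\qquad\text{for } s\ge0,\quad \mu\le\E\max_\UU(W-e).
\end{equation}

\begin{lemma}\label{lem:selection}
Let $\log\#\GG\le2m$. Suppose that for each $f\in\GG$ the variables $\gamma_1(f),\ldots,\gamma_m(f)$ are independent and satisfy $\E e^{\gamma_i(f)/\sigma}\le e^2$. Then
$$
\E\max_{f\in\GG}\frac1m\sum_{i=1}^m\gamma_i(f)\le4\sigma.
$$
\end{lemma}
\begin{proof}
By Jensen's inequality, $\E\max_f\sum_i\gamma_i(f)/\sigma\le\log(\#\GG\cdot e^{2m})\le4m$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lambda}, first part}
We show that the limit exists in $(0,\infty]$. Its finiteness is proved at the end of Section~\ref{sec:lower}. Since $\|u\|_1\le C\EE(u)^{1/2}$ on $C_c^\infty(Q_0)$, the means $\E J(u)^+$ are bounded, and each $\Lambda(N)$ is finite.

\step{Step 1: $\Lambda(N)\to\infty$.}
Fix a non-zero $\psi\in C_c^\infty(Q_0)$ and put $c=\E J(\psi)^+>0$. Given a finite family $\UU$, consider all functions $u+\sum_{Q\in\mathcal S}\psi^Q$ with $u\in\UU$ and $\mathcal S\subset\DD_j$. The mixed term in their energy is $2\int\Delta^2u\sum_{\mathcal S}\psi^Q=O(4^{-j})$. Hence, for fixed $u$,
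$$
\max_{\mathcal S}J\Bigl(u+\sum_{Q\in\mathcal S}\psi^Q\Bigr)-J(u)
$$
differs by $O(4^{-j})$ from an average of $4^j$ independent copies of $J(\psi)^+$. It tends to $c$ in $L^1$ as $j\to\infty$. Therefore $\sup_N\Lambda(N)\ge\sup_N\Lambda(N)+c$, and the supremum is infinite.

\step{Step 2: Removing large functions.}
We claim that for large $N$ there is a family $\UU_N=-\UU_N$ in $C_c^\infty(Q_0)$ with
\begin{equation}\label{eq:pruned}
\#\UU_N\le2N+1,\quad \max_{\UU_N}\|u\|_1\le C\Lambda(N),\quad \E\max_{\UU_N}J\ge\Lambda(N)-C\sqrt{\Lambda(N)}.
\end{equation}
Write $\Lambda=\Lambda(N)$. Choose $\UU$ with $\#\UU\le N$ such that $\Gamma=\max_\UU J$ has mean at least $\Lambda-1$, and let $u_*$ be a maximizer. By scaling, $\E\max_\UU(W-\frac12\EE)\le2^{1/3}\Lambda$. Since $\frac12\EE(u_*)\le\max_\UU(W-\frac12\EE)-\Gamma$, we get $\E\,\EE(u_*)\le4\Lambda$.

The Gaussian Poincar\'e inequality gives $\Var\Gamma\le\E\|u_*\|_1\le C\sqrt\Lambda$, so that $\E\Gamma^2\le C\Lambda^2$. The event $A=\{\EE(u_*)>\Lambda^2\}$ has probability at most $4/\Lambda$, whence $\E\Gamma\ind_A\le C\sqrt\Lambda$. Let $\UU_N$ consist of $0$ and of all $\pm u$ with $u\in\UU$ and $\EE(u)\le\Lambda^2$. Then $\max_{\UU_N}J\ge\Gamma\ind_{A^c}$, which proves~\eqref{eq:pruned}.

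\step{Step 3: Iteration.}
Let $B$ be the least positive integer with $4^B\ge\log(2N+1)$. Put $\GG_0=\{0\}$, and let $\GG_{i+1}$ consist of all sums $f+\sum_{Q\in\DD_{iB}}(u_Q)^Q$ with $f\in\GG_i$ and $u_Q\in\UU_N$. Then $\log\#\GG_i\le2\cdot4^{iB}$.

For fixed $f\in\GG_i$, the maximal increase of $J$ over the choices of the $u_Q$ is $\sum_Q|Q|\Gamma_Q(f)$. The $\Gamma_Q(f)$ are independent, and each has the law of $\max_{\UU_N}(J+l)$ with a linear function $l$ coming from the mixed term in the energy. By~\eqref{eq:lower_tail}, \eqref{eq:pruned} and Lemma~\ref{lem:selection},
$$
\E\max_{\GG_{i+1}}J\ge\E\max_{\GG_i}J+\Lambda(N)-C\sqrt{\Lambda(N)}.
$$
As $\Lambda$ is non-decreasing, it follows that
$$
\liminf_{N'\to\infty}\frac{\Lambda(N')}{\log\log N'}\ge\frac{\Lambda(N)-C\sqrt{\Lambda(N)}}{B\log4}.
$$
The right-hand side is positive for large $N$ by Step~1, and $B\log4=\log\log N+O(1)$. Taking the upper limit as $N\to\infty$ proves the claim.\hfill$\Box$

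\subsection{The second variation of affine surface area}
The function $v(H)=(\det H)^{1/4}$ is concave on positive semidefinite $2\times2$ matrices. For positive definite $H$ and small symmetric $A$,
$$
v(H+A)=v(H)+Dv(H)A-q_H(A)+O(|A|^3),
$$
where
$$
q_H(A)=v(H)\Bigl(\frac18\tr\bigl((H^{-1}A)^2\bigr)-\frac1{32}\bigl(\tr H^{-1}A\bigr)^2\Bigr)\ge0.
$$
For $w>0$ put
$$
J_{w,H}(u)=W(u)-w\int q_H(D^2u),\qquad \theta=(32/3)^{1/3}.
$$

\begin{lemma}\label{lem:affine}
In both statements, $\UU$ denotes a subset of $C_c^\infty(Q_0)$.
\begin{enumerate}
\item[(a)] If $\lambda<\infty$, then for fixed $(w,H)$ and $N\to\infty$,
$$
\sup_{\#\UU\le N}\E\max_\UU J_{w,H}\le\bigl(\theta w^{-1/3}v(H)\lambda+o(1)\bigr)\log\log N.
$$
\item[(b)] Let $\KK$ be a compact set of pairs $(w,H)$ with $w>0$ and $H$ positive definite, and let $0<\gamma<1$. There is $k$ such that, for all large $N$ and every $(w,H)\in\KK$, some family $\UU=-\UU$ satisfies
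$$
\#\UU\le N^k,\quad\max_\UU\|u\|_1\le k\Lambda(N),\quad \E\max_\UU J_{w,H}>\gamma\theta w^{-1/3}v(H)\Lambda(N).
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Write $H=v(H)^2S^2$ with $S$ positive definite and $\det S=1$. Since $\int|D^2u|^2=\EE(u)$ for compactly supported $u$,
$$
\int q_H(D^2(u\circ S))=\frac3{32}\,v(H)^{-3}\EE(u).
$$
Define $s$ by $\sqrt s=\theta w^{-1/3}v(H)$. Then $u\mapsto J_{w,H}(s\,u\circ S)$ has the law of $\sqrt s\,J$. It remains to compare the problem~\eqref{eq:Lambda} on $Q_0$ with the same problem on the parallelogram $SQ_0$.

Either of these two sets contains finitely many disjoint small homothetic copies of the other, of total area $a\ge(1+\gamma)/2$. Their number is bounded uniformly on $\KK$. Place a rescaled copy of a given family on each of them, using the scaling $r^2u(\cdot/r)$, and form all sums. The cardinality is raised to a bounded power, and $\E\max J$ is multiplied by $a$. Packing $Q_0$ with copies of $SQ_0$ and letting $\gamma\uparrow1$ gives~(a). Packing $SQ_0$ with copies of $Q_0$ and using~\eqref{eq:pruned} gives~(b).
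\end{proof}

\section{Dyadic decomposition of convex functions}\label{sec:dyadic}

\subsection{Scales and estimates for the Poisson process}
Constants may now depend on the law of $\zeta$. The Laplace transform of a compound Poisson variable gives
\begin{equation}\label{eq:mgf}
\log\E e^{s\nu_n(\phi)}\le Cs^2\int|\phi|\qquad\text{if } |\phi|\le1,\ |s|\le\sqrt n.
\end{equation}
The Poincar\'e inequality for Poisson processes~\cite[Theorem~18.7]{last_penrose} bounds the variance of a functional by the integral, against the intensity measure, of the mean squared effect of adding one point. Hence, for any family of functions with $|\phi|\le\ind_A$,
\begin{equation}\label{eq:variance}
\Var\sup_\phi\nu_n(\phi)\le\Vol(A).
\end{equation}

Let $L$ be the largest integer with $16^L\sqrt L\le n$. Put
$$
\eta=L^{-1/2},\qquad L'=L-\lceil\sqrt L\rceil,\qquad n_j=n\eta\,16^{-j}.
$$
Then $L\log4\sim\frac12\log n$, $n_j\ge16^{L-j}$ and $n_L\le32$. For $Q\in\DD_j$ and any $g$, a change of variables shows that
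\begin{equation}\label{eq:rescale}
\Bigl(\frac{\nu_Q(g,g+\eta u^Q)}{\sqrt\eta\,|Q|}\Bigr)_u\quad\text{has the law of}\quad\bigl(\nu_{Q_0}(0,u)\bigr)_u\ \text{at intensity } n_j.
\end{equation}
By the central limit theorem, the finite-dimensional distributions converge to those of $W$, uniformly in $j<L'$ and $g$. The same holds if $Q_0$ is replaced by a fixed subsquare and $Q$ by the corresponding part of $Q$.

Given $\lambda'>0$ and $\eps>0$, both bounds will use the weight
\begin{equation}\label{eq:weight}
w(s)=\Bigl(\frac43\beta(1+\eps-s)\Bigr)^{3/4},\quad s\le1,\qquad\text{where }\beta=\theta\lambda'\log4.
\end{equation}
It satisfies
\begin{equation}\label{eq:weight_ode}
w'=-\beta w^{-1/3},\qquad w(0)L^{3/4}\sim\frac43\bigl((1+\eps)\lambda'\bigr)^{3/4}(\log n)^{3/4}.
\end{equation}

\subsection{Approximation by quadratic polynomials}
Fix $R>0$, and let $\FF_R$ be the class of smooth convex functions on $[0,1]^2$ with $|f|+|\nabla f|\le R$. In this section and the next, constants may depend on $R$ but not on $f\in\FF_R$.

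Put $H_Q=\langle D^2f\rangle_Q$, and let $H_j$ be the function equal to $H_Q$ on each $Q\in\DD_j$. Then $(H_j)$ is a martingale, and by convexity
\begin{equation}\label{eq:trace}
\int|D^2f|\le\int\Delta f=\int\tr H_j\le4R.
\end{equation}
For $Q\in\DD_j$ define
$$
\tau_Q=\frac1\eta\sum_{i\ge0}2^{-i}\langle|H_{j+i+1}-H_{j+i}|\rangle_Q,\qquad t_Q=1+\tau_Q,
$$
and let $t_j$ equal $t_Q$ on $Q$. The next lemma is a dyadic endpoint version of a square function estimate of the type introduced by Dorronsoro~\cite{dorronsoro}.

\begin{lemma}\label{lem:square}
For every $s>0$,
$$
\Bigl|\Bigl\{\sum_{j\le L}t_j^2>s^2L\Bigr\}\Bigr|\le\frac Cs,\qquad\text{and}\qquad\sum_{j\le L}\int t_j^{3/4}\le CL.
$$
\end{lemma}
\begin{proof}
Let $E_j$ denote averaging over the squares of $\DD_j$. Consider the sublinear operator
$$
\mathsf SF=\Bigl(\sum_{j\ge0}\Bigl(\sum_{i\ge0}2^{-i}E_j|E_{j+i+1}F-E_{j+i}F|\Bigr)^2\Bigr)^{1/2}.
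$$
Minkowski's inequality and the orthogonality of martingale increments give $\|\mathsf SF\|_2\le2\|F\|_2$. Suppose that $F$ is supported in $P\in\DD_k$ and has mean zero. Outside $P$, only the terms with $j<k\le j+i$ can be non-zero, so
$$
\int_{Q_0\setminus P}\mathsf SF\le\sum_{j<k}\sum_{i\ge k-j}2^{1-i}\|F\|_1\le4\|F\|_1.
$$
By the dyadic Calder\'on--Zygmund decomposition, these two bounds imply that $\mathsf S$ is of weak type $(1,1)$. Since $\sum_j\tau_{Q_j(x)}^2=L\,(\mathsf SD^2f)^2(x)$, where $x\in Q_j(x)\in\DD_j$, the first claim follows from~\eqref{eq:trace}. It implies $\int(L^{-1}\sum_{j\le L}t_j^2)^{3/8}\le C$, and H\"older's inequality gives the second claim.
\end{proof}

Call a function $\phi$ on a union of squares of $\DD_j$ \textit{admissible} if $|\phi|\le1$ and $\phi$ is $2^j$-Lipschitz on each of these squares.

\begin{lemma}\label{lem:parts}
\textup{(a)} If $\phi$ is admissible on $P\in\DD_j$, then
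$$
\Bigl|\int_P\phi\,(D^2f-H_P)\Bigr|\le C\,4^{-j}\eta\tau_P.
$$
\textup{(b)} Let $S$ be a square made of four or nine squares $P\in\DD_j$. If $\phi$ is admissible on $S$ and orthogonal to the affine functions, then for every polynomial $p$ of degree at most $2$,
$$
\Bigl|\int_S\phi\,(f-p)\Bigr|\le C\,16^{-j}\sum_{P\subset S}\bigl(|H_P-D^2p|+\eta\tau_P\bigr).
$$
\end{lemma}
\begin{proof}
On $P$ we have $D^2f-H_P=\sum_{i\ge0}(H_{j+i+1}-H_{j+i})$. The $i$-th term has mean zero on each square of level $j+i$, where the oscillation of $\phi$ is at most $2^{1-i}$. This proves~(a).

For~(b), let $\bar\phi(x_2)$ be the average of $\phi$ over $x_1$. Put $V_1=-\int^{x_1}(\phi-\bar\phi)$ and $V_2=-\int^{x_2}\bar\phi$, integrating from the left and the lower side of $S$, respectively. Since $\int\phi=0$, we have $\int\phi h=\int V\cdot\nabla h$ for all smooth $h$. Taking $h$ linear shows that $V_1$ and $V_2$ have mean zero. Moreover, $2^jV_1/C$ and $2^jV_2/C$ are admissible, so the construction can be repeated. We obtain
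$$
\int_S\phi h=C4^{-j}\sum_{a,b}\int_S\phi_{ab}\,\partial_a\partial_bh
$$
with admissible $\phi_{ab}$. Take $h=f-p$ and use~(a).
\end{proof}

Let $p_Q$ be the polynomial with Hessian $H_Q$ for which $f-p_Q$ is orthogonal to the affine functions on $Q$. We measure distances on $Q$ by
$$
\|g\|_Q=\frac{\sup_Q|g|}{\eta|Q|}.
$$
Let $Q'$ be a child of $Q$. The definition of $\tau_Q$ gives $|H_{Q'}-H_Q|+\eta\tau_{Q'}\le8\eta\tau_Q$. For affine $a$ we have $\int_{Q'}a\,(p_{Q'}-p_Q)=\int_Q\phi\,(f-p_Q)$, where $\phi$ is $a\ind_{Q'}$ minus its orthogonal projection onto the affine functions on $Q$. Lemma~\ref{lem:parts}(b) and the equivalence of norms on polynomials of degree at most $2$ yield
\begin{equation}\label{eq:child}
\|p_{Q'}-p_Q\|_{Q'}\le C\tau_Q.
\end{equation}

Let $\Pol_Q$ be the set of functions $\eta p^Q$, where $p$ is a polynomial of degree at most $2$ with integer coefficients. Elements of $\Pol_Q$ restrict to elements of $\Pol_{Q'}$. A $\|\cdot\|_Q$-ball of radius $t\ge1$ contains at most $Ct^6$ elements of $\Pol_Q$. Rounding the six coefficients of $p_Q$, we obtain $\hat p_Q\in\Pol_Q$ with
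\begin{equation}\label{eq:rounded}
\|\hat p_Q-p_Q\|_Q\le3,\qquad\|\hat p_{Q'}-\hat p_Q\|_{Q'}\le Ct_Q.
\end{equation}
As $f$ runs through $\FF_R$, the polynomial $\hat p_{Q_0}$ stays bounded and takes at most $CL^3$ values.

\subsection{A uniform moment bound}

\begin{lemma}\label{lem:tree}
Let $q\ge1$. For each square $Q$ of level at most $L$ and each $p\in\Pol_Q$, let $U(Q,p)\ge0$ be a random variable which depends only on the weighted points in $Q\times\R$ and satisfies $\E e^{U(Q,p)}\le2$. Then, with probability at least $1-C/L$, all $f\in\FF_R$ satisfy
$$
\sum_{j\le L}\sum_{Q\in\DD_j}|Q|\,U(Q,\hat p_Q)^q\le C_qL.
$$
The constants do not depend on the family $U$.
\end{lemma}
\begin{proof}
A \textit{labelled tree} is a set of dyadic squares of level at most $L$ which contains $Q_0$ and the parent $Q^+$ of each of its other members $Q$, together with labels $r_Q\in\Pol_Q$. We require $r_{Q_0}$ to be a possible value of $\hat p_{Q_0}$. Give such a tree the weight
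$$
\prod_{Q\ne Q_0}b\,(1+\|r_Q-r_{Q^+}\|_Q)^{-7}.
$$
The constant $b>0$ is chosen so that each factor, summed over $r_Q$, is at most $1/16$. Since $(1+2/16)^4\le2$, induction on the depth shows that the trees with a given root label have total weight at most $2$.

Multiply the weight by $\prod_{Q\in\mathcal S}\frac12e^{U(Q,r_Q)}$, where $\mathcal S$ is the set of squares of the tree of maximal level. By independence, the sum of these products over all trees has mean at most $CL^3$. So, with probability at least $1-C/L$, each product is at most $L^4$. We work on this event.

Fix $f$, a level $j$ and a non-empty set $\mathcal S\subset\DD_j$. Apply the bound to the tree generated by $\mathcal S$, with labels $\hat p_Q$. By~\eqref{eq:rounded},
$$
\sum_{Q\in\mathcal S}U(Q,\hat p_Q)\le C\log L+C\sum_{P}\log(2t_P),
$$
where $P$ runs through the strict ancestors of the members of $\mathcal S$. There are at most $\#\mathcal S$ of them at each level. Put $r=2q$ and $A_i=\int t_i^{3/4}\ge1$. Since $(\log2t)^r\le C_qt^{3/4}$ for $t\ge1$, H\"older's inequality bounds the right-hand side by
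$$
C_q(\#\mathcal S)^{1-1/r}\,4^{j/r}b_j,\qquad b_j=4^{-j/r}\log L+\sum_{i<j}4^{-(j-i)/r}A_i^{1/r}.
$$
Thus the $k$-th largest of the numbers $U(Q,\hat p_Q)$, $Q\in\DD_j$, is at most $C_q(4^j/k)^{1/r}b_j$. Summing over $k$ gives $\sum_{Q\in\DD_j}|Q|U(Q,\hat p_Q)^q\le C_qb_j^q$. Finally, by Young's convolution inequality and Lemma~\ref{lem:square},
$$
\sum_{j\le L}b_j^q\le C_q(\log L)^q+C_q\sum_{i\le L}A_i^{1/2}\le C_qL.\qedhere
$$
\end{proof}

For a square $Q$ of level less than $L$ put
$$
z_Q=\frac1{\sqrt\eta\,|Q|}\sum_{Q'\text{ child of }Q}\nu_{Q'}(\hat p_Q,\hat p_{Q'}).
$$

\begin{proposition}\label{prop:decomposition}
With probability tending to $1$, uniformly in $f\in\FF_R$,
$$
\nu_{Q_0}(0,f)=\sqrt\eta\sum_{j<L}\sum_{Q\in\DD_j}|Q|z_Q+O(L^{1/4}),\qquad
\sum_{j<L}\sum_{Q\in\DD_j}|Q|\,|z_Q|^{9/8}\le CL.
$$
In particular, $|\nu_{Q_0}(0,f)|\le CL^{3/4}$.
\end{proposition}
\begin{proof}
For $p\in\Pol_Q$ let
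$$
U(Q,p)=\max_{Q'\text{ child of }Q}\ \sup_{p'\in\Pol_{Q'}}\frac{|\nu_{Q'}(p,p')|}{\sqrt\eta\,|Q'|\,(1+\|p'-p\|_{Q'})^{5/8}}.
$$
By~\eqref{eq:mgf} and~\eqref{eq:rescale}, a ratio with $1+\|p'-p\|_{Q'}=t$ exceeds $s$ with probability at most $Ce^{-st^{1/8}}$. Summing over $p'$ gives $\PP[U(Q,p)>s]\le Ce^{-s}$. Hence Lemma~\ref{lem:tree} applies to a constant multiple of $U$. By~\eqref{eq:rounded} and Young's inequality,
$$
|z_Q|^{9/8}\le C\bigl(t_Q^{5/8}U(Q,\hat p_Q)\bigr)^{9/8}\le C\bigl(t_Q^{3/4}+U(Q,\hat p_Q)^{18}\bigr).
$$
Lemmas~\ref{lem:square} and~\ref{lem:tree} give the second estimate.

The error in the first formula is $\nu_{Q_0}(0,\hat p_{Q_0})+\sum_{Q\in\DD_L}\nu_Q(\hat p_Q,f)$. By~\eqref{eq:mgf} and a union bound, its first term is $O(\log L)$ with probability tending to $1$.

For $Q\in\DD_L$ and $p\in\Pol_Q$, let $N(s)$ be the sum of the $|\zeta_i|$ over the points $(x,y)\in Q\times\R$ with $|y-p(x)|\le s\eta|Q|$. This is a compound Poisson process of rate at most $64$. For a suitable $C_1$, the process $e^{N(s)-C_1s}$ is a supermartingale. Hence $U'(Q,p)=\sup_{s\ge0}(N(s)-C_1s)$ has tail at most $e^{-s}$. Since $n^{-1/2}\le\sqrt\eta|Q|$,
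$$
|\nu_Q(\hat p_Q,f)|\le\sqrt\eta\,|Q|\bigl(U'(Q,\hat p_Q)+C\|f-\hat p_Q\|_Q\bigr).
$$
The embedding $W^{2,1}(Q)\subset L^\infty(Q)$ and the Poincar\'e inequality give
$$
\sup_Q|f-p_Q|\le C\int_Q|D^2f-H_Q|\le C|Q|\tr H_Q.
$$
By~\eqref{eq:trace}, $\sum_{\DD_L}|Q|\,\|f-\hat p_Q\|_Q\le C\sqrt L$. By Lemma~\ref{lem:tree} with $q=2$, also $\sum_{\DD_L}|Q|U'(Q,\hat p_Q)\le C\sqrt L$. The error is therefore $O(\sqrt{\eta L})=O(L^{1/4})$. The last assertion follows from H\"older's inequality.
\end{proof}

\section{The sharp upper bound for convex graphs}\label{sec:upper}

In this section we use that $\lambda<\infty$. The proof of this fact in Section~\ref{sec:lower} does not depend on the present section.

\begin{proposition}\label{prop:upper}
For all $R,\delta>0$, with probability tending to $1$, every $f\in\FF_R$ satisfies
$$
\nu_{Q_0}(0,f)\le\bigl(c_*\,v(H_{Q_0})+\delta\bigr)(\log n)^{3/4}.
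$$
\end{proposition}

Fix $\lambda'>\lambda$ and $\eps>0$, and define $\beta$ and $w$ by~\eqref{eq:weight}. We then choose a large number $M=2^m$, next a large integer $B\ge mM$, and finally let $n\to\infty$. Constants $C_M$ may depend on $R,\lambda',\eps,M$, but not on $B$ or $n$. Constants $C$ do not depend on $\lambda',\eps,M,B$.

\subsection{Regular squares}
For $Q\in\DD_j$ with $j<L'$, put $a_i=\langle t_{j+i}^2\rangle_Q$. Call $Q$ \textit{regular} if
$$
\tr H_Q\le M\qquad\text{and}\qquad\Theta_Q:=a_B+\sum_{i=0}^B\bigl(2^{-i}+B^{-1}\bigr)a_i\le M^3.
$$

\begin{lemma}\label{lem:regular}
For large $n$ and all $f\in\FF_R$, the areas of the irregular squares of level less than $L'$ sum to at most $CL/M$.
\end{lemma}
\begin{proof}
The condition on the trace is handled by~\eqref{eq:trace}. Define $\Theta'_Q$ like $\Theta_Q$, but with
$$
t_j'=t_j\ind_{\{t_0^2+\ldots+t_j^2\le M^2L\}}
$$
in place of $t_j$. Since $\sum_jt_j'^2\le M^2L$, we have $\sum_Q|Q|\Theta_Q'\le5M^2L$. So the squares with $\Theta_Q'>M^3$ contribute at most $5L/M$.

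If $\Theta_Q\ne\Theta_Q'$ for $Q\in\DD_j$, there are two possibilities. The first is that $\sum_{i<j}t_i^2>M^2L/2$ on all of $Q$. By Lemma~\ref{lem:square}, such squares contribute at most $C/M$ per level. The second is that $t_P^2\ge M^2L/(2B+2)$ for some dyadic $P\subset Q$ of level at most $j+B$. By the second estimate of Lemma~\ref{lem:square}, such squares contribute $O(L^{5/8})$ in total, since $B$ is fixed.
\end{proof}

Let $Q\in\DD_j$ be regular. Define functions $g,g_i,\pi_i$ on $Q_0$ by
$$
\eta g^Q=f-\hat p_Q,\qquad \eta g_i^Q=p_P-\hat p_Q,\qquad\eta\pi_i^Q=\hat p_P-\hat p_Q,
$$
where the last two identities hold on each $P\in\DD_{j+i}$ contained in $Q$. Derivatives of $g_i$ and $\pi_i$ are taken piecewise. Let $G_Q$ be the function $(H_{j+B}-H_Q)/\eta$, transported from $Q$ to $Q_0$. We call $\pi=(\pi_m,\pi_B)$ the \textit{pattern} of $Q$. Let $\Pi$ be the set of all patterns of regular squares, for all $f$ and $n$. Finally, put $I=[1/M,1-1/M)^2$.

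\begin{lemma}\label{lem:pattern}
Let $B$ be large. Then $\log\#\Pi\le C_MB4^B$, the component $\pi_m$ takes at most $C_M$ values, and $|\pi_m|,|\pi_B|\le C_M$. For every $\pi\in\Pi$ there is $u_\pi\in C_c^\infty(Q_0)$ with
\begin{equation}\label{eq:close}
\|u_\pi-\pi_B\|_{L^1(I)}\le C_M4^{-B}\sqrt B,\qquad\|D^2u_\pi\|_2^2\le C_MB.
\end{equation}
Moreover, for every regular square $Q$ with pattern $\pi$ and every non-negative quadratic form $q$ on symmetric matrices,
\begin{equation}\label{eq:energy}
\int q(D^2u_\pi)\le\int q(G_Q)+C_M\|q\|\sqrt B.
\end{equation}
\end{lemma}
\begin{proof}
We transport the functions $t_{j+i}$ from $Q$ to $Q_0$. The polynomial $g_0$ has bounded coefficients. By~\eqref{eq:child},
$$
|D^k(g_{i+1}-g_i)|\le C\,2^{(k-2)i}\,t_{j+i},\qquad k=0,1,2.
$$
Regularity gives $t_{j+i}\le2^i\sqrt{a_i}\le2^{3i/2}M^{3/2}$ for $i\le B$. Hence $g_i$ and $\pi_i$ are bounded by $C_M$. Each of the $4^i$ pieces of $\pi_i$ is determined by six integers of size at most $C_M4^i$, which proves the statements on cardinalities. Regularity and the orthogonality of martingale increments also give
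\begin{equation}\label{eq:gB}
\|g_B\|_2+\|\nabla g_B\|_2\le C_M,\qquad\|D^2g_B\|_2^2\le C_MB.
\end{equation}
By the construction of the rounded polynomials,
\begin{equation}\label{eq:pi_vs_g}
|\pi_B-g_B|\le3\cdot4^{-B},\qquad|D^2g_B-D^2\pi_B|+|G_Q-D^2\pi_B|\le C.
\end{equation}

For each $\pi\in\Pi$, fix one function $f$ and one square producing it. Let $\rho$ be a fixed smooth even probability density, rescaled to have support in the disc of radius $\ell=2^{-B}$, and put $\tilde g=\rho*g$. Let $P\in\DD_B$ not touch the boundary of $Q_0$. Denote by $s_P$ the sum of the values of $|D^2g_B|+t_{j+B}$ on $P$ and its eight neighbours. By~\eqref{eq:gB} and regularity, $\sum_P|P|s_P^2\le C_MB$.

Let $A_P$ be the orthogonal projection of $L^2(P)$ onto the affine functions. For $x\in P$ and $|\alpha|\le1$, the functional $h\mapsto\partial^\alpha(\rho*h-A_Ph)(x)$ vanishes on affine functions. It has the form $C\ell^{-2-|\alpha|}\int\phi h$ with $\phi$ admissible on the nine squares, so Lemma~\ref{lem:parts}(b) applies. Also, $A_Pg=A_Pg_B$ and $|\partial^\alpha(g_B-A_Pg_B)|\le C\ell^{2-|\alpha|}|D^2g_B|$ on $P$. Together, these facts give
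\begin{equation}\label{eq:mollified}
|\partial^\alpha(\tilde g-g_B)|\le C\ell^{2-|\alpha|}s_P\quad\text{on }P,\qquad|\alpha|\le1.
\end{equation}
By Lemma~\ref{lem:parts}(a), $|D^2\tilde g-\rho*D^2g_B|$ is bounded on $P$ by $C$ times the sum of the values of $t_{j+B}$ on the nine squares. Its $L^2$-norm over the union of all such $P$ is therefore at most $C\sqrt{a_B}\le C_M$.

Choose $\chi\in C_c^\infty(Q_0)$, depending only on $M$, with $0\le\chi\le1$ and $\chi=1$ on $I$. For large $B$, its support is covered by the squares $P$ considered above. Put $u_\pi=\chi\tilde g$. The first bound in~\eqref{eq:close} follows from~\eqref{eq:pi_vs_g} and~\eqref{eq:mollified}. By~\eqref{eq:gB} and~\eqref{eq:mollified}, the terms of $D^2u_\pi$ containing derivatives of $\chi$ have $L^2$-norm at most $C_M$. Using~\eqref{eq:pi_vs_g}, we obtain
$$
\|D^2u_\pi-\chi\,(\rho*G_Q)\|_2\le C_M,\qquad\|G_Q\|_2^2\le C_MB
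$$
for every regular $Q$ with pattern $\pi$. Jensen's inequality gives $\int q(\chi\,(\rho*G_Q))\le\int q(G_Q)$, and the remaining claims follow.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:upper}}
Let $\KK$ be the compact set of pairs $(\omega,H)$ such that $w(1)\le\omega\le w(0)$ and the eigenvalues of $H$ lie in $[\eps,M+\eps]$. Call a vector $(Z_\pi)_{\pi\in\Pi}$ \textit{exceptional} if for some $(\omega,H)\in\KK$,
\begin{equation}\label{eq:exceptional}
\max_{\pi\in\Pi}\Bigl(Z_\pi-\omega\int q_H(D^2u_\pi)\Bigr)\ge\beta B\,\omega^{-1/3}v(H).
\end{equation}
The exceptional vectors form a closed set.

\step{Step 1: The Gaussian vector is rarely exceptional.}
Take $Z_\pi=W_I(\pi_m,\pi_B)$, and denote the left-hand side of~\eqref{eq:exceptional} by $\Gamma(\omega,H)$. Write
$$
Z_\pi=W_I(0,u_\pi)+W_I(u_\pi,\pi_B)-W_I(0,\pi_m).
$$
The expected maximum of $N$ centered Gaussian variables with variances at most $\sigma^2$ is at most $\sigma\sqrt{2\log N}$. So, by Lemma~\ref{lem:pattern}, the last two terms contribute at most $C_MB^{3/4}$ to $\E\Gamma(\omega,H)$. The first term is the conditional expectation of $W(u_\pi)$ given the restriction of $\xi$ to $I\times\R$. By Jensen's inequality and Lemma~\ref{lem:affine}(a), for fixed $(\omega,H)$ and $B\to\infty$,
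$$
\E\Gamma(\omega,H)\le\bigl(\theta\lambda\log4\cdot\omega^{-1/3}v(H)+o(1)\bigr)B.
$$
Also, $\Var\Gamma(\omega,H)\le\max_\pi\Var Z_\pi\le C_M$.

By~\eqref{eq:close}, the function $\Gamma/B$ is Lipschitz on $\KK$ with constant $C_M$. Since $\beta>\theta\lambda\log4$, Chebyshev's inequality on a finite net of $\KK$, independent of $B$, shows that $(Z_\pi)$ is exceptional with probability tending to $0$ as $B\to\infty$. Fix $B$ so large that this probability is less than $e^{-M}$, and that the error term in~\eqref{eq:energy} is at most $\eps B$ for all $q=\omega q_H$ with $(\omega,H)\in\KK$.

\step{Step 2: Discarding bad squares.}
For a square $Q$ of level less than $L'$, let $I_Q\subset Q$ be the part corresponding to $I\subset Q_0$. For $p\in\Pol_Q$ put
$$
Z_\pi(Q,p)=\frac{\nu_{I_Q}(p+\eta\pi_m^Q,\,p+\eta\pi_B^Q)}{\sqrt\eta\,|Q|}.
$$
By~\eqref{eq:rescale} and Step~1, for large $n$ this vector is exceptional with probability at most $e^{-M}$. Apply Lemma~\ref{lem:tree} with $q=1$ to $M$ times the indicator of this event.

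Call $Q$ \textit{good} if it is regular and $(Z_\pi(Q,\hat p_Q))_\pi$ is not exceptional. Together with Lemma~\ref{lem:regular}, we obtain that with probability tending to $1$, for all $f\in\FF_R$,
$$
\sum_{Q\text{ good}}|Q|\ge(1-C/M)L.
$$
For a good square $Q\in\DD_j$ with pattern $\pi$, put $S_Q=Z_\pi(Q,\hat p_Q)$. By telescoping, $|Q|S_Q$ is the sum of $|P|z_P$ over the dyadic squares $P\subset I_Q$ of levels $j+m,\ldots,j+B-1$. Hence
$$
\frac1B\sum_{Q\text{ good}}|Q|S_Q=\sum_P\alpha_P|P|z_P,
$$
where $P$ runs through the squares of level less than $L$, $0\le\alpha_P\le1$, and
$$
\sum_P\alpha_P|P|=|I|\Bigl(1-\frac mB\Bigr)\sum_{Q\text{ good}}|Q|\ge(1-C/M)L.
$$
Apply H\"older's inequality to $\sum_P(1-\alpha_P)|P|z_P$. Proposition~\ref{prop:decomposition} gives
\begin{equation}\label{eq:reduced}
\frac{\nu_{Q_0}(0,f)}{L^{3/4}}\le\frac1{LB}\sum_{Q\text{ good}}|Q|S_Q+CM^{-1/9}+o(1).
\end{equation}

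\step{Step 3: Summation over the levels.}
Write $v_\eps(H)=v(H+\eps\,\mathrm{Id})$, $w_j=w(j/L)$ and $\mathsf V_j=\int v_\eps(H_j)$. For $Q\in\DD_j$ put
$$
d_Q=v_\eps(H_Q)-\langle v_\eps(H_{j+B})\rangle_Q.
$$
By concavity, $d_Q\ge0$ for all $Q$, and the sequence $\mathsf V_j$ is non-increasing. If $Q$ is regular, then $G_Q$ has mean zero and is bounded by a constant independent of $n$. Taylor's formula therefore gives
$$
\int q_{H_Q+\eps\,\mathrm{Id}}(G_Q)=Ld_Q+O(\eta).
$$
For good $Q$, inequality~\eqref{eq:exceptional} fails at $(w_j,H_Q+\eps\,\mathrm{Id})$. Together with~\eqref{eq:energy}, this yields
$$
S_Q\le w_jLd_Q+\beta Bw_j^{-1/3}v_\eps(H_Q)+2\eps B
$$
for large $n$. The right-hand side is non-negative for every $Q$, so we may sum it over all squares:
$$
\frac1{LB}\sum_{Q\text{ good}}|Q|S_Q\le\sum_{j<L'}\Bigl(\frac{w_j(\mathsf V_j-\mathsf V_{j+B})}B+\frac{\beta w_j^{-1/3}\mathsf V_j}L\Bigr)+2\eps.
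$$
By~\eqref{eq:weight_ode}, $\beta w_j^{-1/3}/L=(w_{j-B}-w_j)/B+O(L^{-2})$. The $j$-th summand is thus
$$
\frac{w_{j-B}\mathsf V_j-w_j\mathsf V_{j+B}}B+O(L^{-2}).
$$
The sum telescopes and is at most $w(0)\mathsf V_0+o(1)$. Inserting this into~\eqref{eq:reduced}, we arrive at
$$
\frac{\nu_{Q_0}(0,f)}{L^{3/4}}\le w(0)\,v_\eps(H_{Q_0})+2\eps+CM^{-1/9}+o(1).
$$
In view of~\eqref{eq:weight_ode}, it remains to take $\lambda'$ close to $\lambda$, $\eps$ small and $M$ large.\hfill$\Box$

\section{The sharp lower bound for convex graphs}\label{sec:lower}

For a smooth convex function $f$ on $[0,1]^2$, write $\Omega(f)=\int v(D^2f)$.

\begin{proposition}\label{prop:lower}
Let $f_*$ be smooth on $[0,1]^2$ with positive definite Hessian, and let $\delta>0$. Let $\FF$ be the class of functions $f$ with positive definite Hessian such that $f-f_*\in C_c^\infty(Q_0)$ and $\|f-f_*\|_{C^1}\le\delta$. For every $c<\frac43\lambda^{3/4}$ and all large $n$, there is a finite set $\GG\subset\FF$ with
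$$
\E\max_{f\in\GG}\nu_{Q_0}(f_*,f)\ge c\,\Omega(f_*)(\log n)^{3/4}.
$$
The value $\lambda=\infty$ is not excluded here.
\end{proposition}
\begin{proof}
Fix $0<\lambda'<\lambda$ and $\eps>0$, and define $\beta$ and $w$ by~\eqref{eq:weight}. Fix a large $M$. Let $\KK$ be the set of pairs $(\omega,H)$ such that $w(1)\le\omega\le w(0)$ and the eigenvalues of $H$ lie in $[1/M,M]$.

\step{Step 1: The building blocks.}
Choose $\gamma<1$ with $\gamma\lambda>\lambda'$, and let $k$ be as in Lemma~\ref{lem:affine}(b). Put
$$
B=\Bigl\lfloor\frac{\gamma\Lambda(N)}{\lambda'\log4}\Bigr\rfloor,\qquad\sigma^2=k\Lambda(N).
$$
Fix $N$ so large that the lemma applies, $k\log N\le4^B$ and $4\sigma\le\eps B$. For each $(\omega,H)\in\KK$ we obtain a symmetric family $\UU=\UU(\omega,H)$ with
\begin{equation}\label{eq:blocks}
\log\#\UU\le4^B,\qquad\max_\UU\|u\|_1\le\sigma^2,\qquad\E\max_\UU J_{\omega,H}>\beta B\omega^{-1/3}v(H).
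\end{equation}
For a fixed family, the last inequality persists in a neighbourhood of $(\omega,H)$. By compactness, we may assume that only finitely many different families occur.

\step{Step 2: The construction.}
Let $i_0=\lceil\log_2L\rceil$, $i_1=\lfloor L'/B\rfloor$ and $w_i=w(iB/L)$. We define sets $\GG_i$ for $i_0\le i\le i_1$, starting from $\GG_{i_0}=\{f_*\}$. Given $f\in\GG_i$, call $Q\in\DD_{iB}$ \textit{active} if the eigenvalues of $H_Q=\langle D^2f\rangle_Q$ lie in $[1/M,M]$. The \textit{successors} of $f$ are the functions
$$
f+\eta\sum_{Q\text{ active}}(u_Q)^Q,\qquad u_Q\in\UU(w_i,H_Q).
$$
Let $\GG_{i+1}$ consist of all successors of elements of $\GG_i$. Then $\log\#\GG_i\le2\cdot4^{iB}$.

Summing geometric series, we find that $\|f-f_*\|_{C^1}=O(\eta)$ and $|D^3f|=O(\eta2^{iB})$ for $f\in\GG_i$. Here we used $2^{i_0B}\ge1/\eta$. So, on an active square, the Hessians of $f$ and of its successors equal $H_Q+O(\eta)$. On the other squares nothing changes. By induction, $\GG_i\subset\FF$ for large $n$.

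All these functions satisfy $\int\Delta f=\int\Delta f_*$, and hence $\Omega(f)\le C$, with $C$ depending only on $f_*$. If $H$ has an eigenvalue outside $[1/M,M]$, then $v(H)\le M^{-1/4}(1+\tr H)$. Together with Jensen's inequality, this gives
\begin{equation}\label{eq:active}
\sum_{Q\text{ active}}|Q|\,v(H_Q)\ge\Omega(f)-CM^{-1/4}.
\end{equation}

\step{Step 3: The gain at one step.}
For fixed $f\in\GG_i$, maximize
\begin{equation}\label{eq:objective}
\eta^{-1/2}\nu_{Q_0}(f,f')+Lw_i\bigl(\Omega(f')-\Omega(f)\bigr)
\end{equation}
over the successors $f'$ of $f$. The maximum equals $\sum_{Q\text{ active}}|Q|\Gamma_Q(f)$ with independent variables $\Gamma_Q(f)$. By Taylor's formula,
$$
\Gamma_Q(f)=\max_{u\in\UU(w_i,H_Q)}\Bigl(Z(u)-w_i\int q_{H_Q}(D^2u)+l(u)\Bigr)+O(\eta).
$$
Here $Z$ is the process in~\eqref{eq:rescale} with $g=f$, and $l$ is a deterministic linear function.

By Skorokhod's theorem, we may couple $Z$ and $W$ on the finite family so that $\max_u|Z(u)-W(u)|\to0$ in probability, uniformly in $i<i_1$. By~\eqref{eq:mgf}, all exponential moments of this maximum then tend to $1$. Put $\mu_Q=\beta Bw_i^{-1/3}v(H_Q)$. Use the Cauchy--Schwarz inequality, \eqref{eq:blocks}, and~\eqref{eq:lower_tail} with $s=2/\sigma$. For large $n$ we get
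$$
\E e^{(\mu_Q-\Gamma_Q(f))/\sigma}\le e\,(1+o(1))\le e^2.
$$
Set $\mu_Q=\Gamma_Q=0$ on inactive squares. Lemma~\ref{lem:selection} gives
\begin{equation}\label{eq:one_step}
\E\max_{f\in\GG_i}\sum_{Q\in\DD_{iB}}|Q|\bigl(\mu_Q-\Gamma_Q(f)\bigr)\le4\sigma\le\eps B.
\end{equation}

\step{Step 4: Summation over the steps.}
Put $f_{i_0}=f_*$, and let $f_{i+1}$ be a successor of $f_i$ maximizing~\eqref{eq:objective}. Write $\Omega_i=\E\,\Omega(f_i)$. By~\eqref{eq:active} and~\eqref{eq:one_step},
$$
\eta^{-1/2}\,\E\nu_{Q_0}(f_i,f_{i+1})+Lw_i(\Omega_{i+1}-\Omega_i)\ge\beta Bw_i^{-1/3}\bigl(\Omega_i-CM^{-1/4}\bigr)-\eps B.
$$
By~\eqref{eq:weight_ode}, $\beta Bw_i^{-1/3}=L(w_{i-1}-w_i)+O(1/L)$. Dividing by $L$, we obtain
$$
\frac{\E\nu_{Q_0}(f_i,f_{i+1})}{L^{3/4}}\ge w_{i-1}\Omega_i-w_i\Omega_{i+1}-\frac BL\Bigl(\frac{C\beta}{w(1)^{1/3}M^{1/4}}+\eps\Bigr)-O(L^{-2}).
$$
Summation over $i_0\le i<i_1$ gives
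$$
\frac{\E\nu_{Q_0}(f_*,f_{i_1})}{L^{3/4}}\ge w(0)\,\Omega(f_*)-Cw(1)-\frac{C\beta}{w(1)^{1/3}M^{1/4}}-\eps-o(1).
$$
Choose $\lambda'$ with $\frac43\lambda'^{3/4}>c$. Then take $\eps$ small, so that $w(1)$ is small, and then $M$ large. By~\eqref{eq:weight_ode}, the claim holds with $\GG=\GG_{i_1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lambda}, second part]
Apply Proposition~\ref{prop:lower} with $f_*(x)=|x|^2/2$ and $\delta=1$. Then $\FF\subset\FF_R$ for an absolute constant $R$. By Proposition~\ref{prop:decomposition} and~\eqref{eq:variance}, the expected maximum is at most $CL^{3/4}$. Hence $\lambda<\infty$.
\end{proof}

\section{From graphs to convex bodies: Proof of Theorems~\ref{theo:local}, \ref{theo:main} and~\ref{theo:V1}}\label{sec:global}

Write $a_n=(\log n)^{3/4}$. The map $(x,y)\mapsto(x_Q+|Q|^{1/2}x,|Q|y)$ transfers Propositions~\ref{prop:upper} and~\ref{prop:lower} to any square $Q$. Replacing $\zeta$ by $-\zeta$, we see that both also hold for $-\nu_n$. By Proposition~\ref{prop:upper} and~\eqref{eq:variance}, every family $\FF$ of smooth convex functions which is bounded in $C^1(Q)$ satisfies
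\begin{equation}\label{eq:upper_mean}
\limsup_{n\to\infty}\frac1{a_n}\,\E\sup_{f\in\FF}\bigl(-\nu_Q(0,f)\bigr)\le c_*|Q|\sup_{f\in\FF}v\bigl(\langle D^2f\rangle_Q\bigr).
\end{equation}
Another consequence of~\eqref{eq:variance} will be used repeatedly. For a fixed finite number of uniformly bounded families of sets, the expected supremum over their union exceeds the largest of the individual expected suprema by $O(1)$.

\subsection{Proof of Theorem~\ref{theo:local}}

\step{Step 1: The upper bound for bodies with interior points.}
Let $T_0$ contain a ball of radius $4r$. Partition $\R^3$ into congruent cubes of diameter less than $r$ whose faces meet $\partial T_0$ in a set of zero surface measure. For small $\delta$ and $d_H(T,T_0)<\delta$, the symmetric difference $T\triangle T_0$ meets only those cubes whose closure meets $\partial T_0$.

Let $V$ be such a cube, and let $z\in\overline V\cap\partial T_0$. Choose orthonormal coordinates $(x,y)$ with origin $z$ and with the $y$-axis pointing to the center of the ball. For $T$ close to $T_0$, the lower boundary of $T$ over the disc $|x|<3r$ is the graph of a convex function $f_T$, and
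$$
T\cap V=\{y\ge f_T(x)\}\cap V.
$$
As $T\to T_0$, the functions $f_T$ converge locally uniformly to $f_0=f_{T_0}$. They are therefore uniformly Lipschitz on $|x|\le2r$, and their Hessian measures converge vaguely.

Let $A$ be the projection of $\overline V\cap\partial T_0$ to the $x$-plane. Take a translate of the dyadic grid whose lines are null sets for the Hessian measure of $f_0$. Let $\mathcal S_j$ be the set of its squares of side $2^{-j}$ at distance at most $2^{-j}$ from $A$. As $j\to\infty$,
\begin{equation}\label{eq:riemann}
\sum_{Q\in\mathcal S_j}|Q|\,v\Bigl(\frac{D^2f_0(Q)}{|Q|}\Bigr)\to\int_{\overline V\cap\partial T_0}\kappa^{1/4}\,\dd\mathcal H^2.
\end{equation}
Indeed, the averages of the Hessian measure converge almost everywhere to the pointwise Hessian. The integrands are bounded in $L^2$ because $v(H)^2\le\tr H$.

Fix a large $j$. For small $\delta$, the set $(T\triangle T_0)\cap V$ projects into the union of the squares of $\mathcal S_j$. Then $\nu_n(T\cap V)-\nu_n(T_0\cap V)$ is the conditional expectation of
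$$
-\sum_{Q\in\mathcal S_j}\nu_Q(f_0,f_T)
$$
given the weighted points in $V$. By Remark~\ref{rem:measurable}, we may assume that $T$ is smooth. Jensen's inequality and~\eqref{eq:upper_mean} now bound the upper limit of
$$
\frac1{a_n}\,\E\sup_{d_H(T,T_0)<\delta}\nu_n(T\cap V)
$$
by $c_*$ times the left-hand side of~\eqref{eq:riemann}, up to an error which tends to $0$ with $\delta$. Sum over $V$, let $\delta\downarrow0$, and then let $j\to\infty$. This gives the upper bound $c_*\Omega(T_0)$.

\step{Step 2: The upper bound for flat sets.}
Let $G(n)=\E\sup_{T\subset(0,1)^3}\nu_n(T)$, for real $n>0$. By affine invariance, the corresponding quantity for an open box of volume $b$ is $\sqrt b\,G(bn)$.

The space of compact convex subsets of $[0,1]^3$ is compact. Cover it by finitely many open families of two kinds. A family of the first kind is a small ball around a body with interior points, on which the expected supremum is $O(a_n)$ by Step~1. A family of the second kind consists of the subsets of an open box of volume $1/4$. For large $n$ we get
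$$
G(n)\le\max\Bigl\{Ca_n,\ \frac12G(n/4)\Bigr\}+C.
$$
Since $G(n)\le2\sqrt n$, iteration shows that $G(n)=O(a_n)$. If $T_0$ has no interior points, it lies in open boxes of arbitrarily small volume. This gives the upper bound $0=c_*\Omega(T_0)$.

\step{Step 3: The lower bound.}
Since $\E\nu_n(T_0)=0$, we may assume that $T_0$ has interior points. Convolve its support function with a smooth approximate identity on the rotation group, and add the support function of a small ball. We obtain smooth bodies $T_k\to T_0$ of positive curvature. The Hessian of the convolution dominates the convolution of the absolutely continuous part of the Hessian measure. Along a subsequence, therefore, $\liminf F_{T_k}\ge F_{T_0}$ almost everywhere. By~\eqref{eq:asa_dual} and Fatou's lemma, $\liminf\Omega(T_k)\ge\Omega(T_0)$. So it suffices to prove the lower bound, for every $\delta>0$, when $T_0$ is smooth with positive curvature.

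Use the cubes and coordinates of Step~1. Given $\eps>0$, choose finitely many disjoint closed pieces of $\partial T_0$ which together carry all but $\eps$ of $\Omega(T_0)$. We require each piece to lie in the interior of a cube and to be the graph of a function $f_*$ over a square $Q$. Replace each $f_*$ by a function $f$ from the corresponding set $\GG$ of Proposition~\ref{prop:lower}.

If the perturbations are small enough in $C^1$, the result is a smooth closed surface of positive curvature. It bounds a convex body $T$ with $d_H(T,T_0)<\delta$, and
$$
\nu_n(T)=\nu_n(T_0)-\sum_{\text{pieces}}\nu_Q(f_*,f).
$$
The functions $f$ can be chosen separately on the pieces. By Proposition~\ref{prop:lower} for $-\nu_n$, the lower limit in question is at least $c_*(\Omega(T_0)-\eps)$.\hfill$\Box$

\subsection{Proof of Theorems~\ref{theo:main} and~\ref{theo:V1}}
Cover the compact space $\{T\subset K\}$ by finitely many small balls and apply the upper bound of Theorem~\ref{theo:local}. Apply the lower bound to a slightly shrunken copy of a maximizer of $\Omega$, placed in the interior of $K$. This gives
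$$
\E\sup_{T\subset K}\nu_n(T)\sim c_*\Omega^*(K)\,a_n.
$$
The Poisson process in $K$ can be realized as $X_1,\ldots,X_N$, where $N$ is an independent Poisson variable with mean $n$. Replacing $N$ by $n$ changes the expected supremum by at most $n^{-1/2}\,\E|N-n|\,\E|\zeta|\le1$. Hence
\begin{equation}\label{eq:binomial}
\E\sup_{T\subset K}\Bigl(\sum_{i=1}^n\zeta_i\ind_T(X_i)-n\,\E\zeta\,\Vol(T)\Bigr)\sim c_*\Omega^*(K)\sqrt n\,a_n.
\end{equation}
For standard normal $\zeta$, this proves Theorem~\ref{theo:V1} by Sudakov's formula.

Now take $\zeta=1$ or $\zeta=-1$. Moving one point changes the supremum in~\eqref{eq:binomial} by at most $1$. By the bounded differences inequality, it deviates from its mean by more than $s\sqrt n$ with probability at most $2e^{-2s^2}$. For $s=\eps a_n$ these probabilities are summable. This proves the first part of Theorem~\ref{theo:main}.

For the second part, fix $\delta>0$. The sets $T\subset K$ at distance at least $\delta$ from all maximizers of $\Omega$ form a compact family. By upper semicontinuity, $\Omega\le\Omega^*(K)-2\eps$ on this family for some $\eps>0$. Repeat the covering, the passage from $N$ to $n$ and the concentration argument for this family. Almost surely, for all large $n$, all its members satisfy
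$$
|D_n(T)|\le c_*(\Omega^*(K)-\eps)\sqrt n\,a_n.
$$
Hence the family contains $T_n$ for only finitely many $n$. Taking $\delta=1,\frac12,\frac13,\ldots$ completes the proof.\hfill$\Box$

\end{document}
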